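# Positive scalar curvature with singularities of codimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schoen conjectured that singularities of codimension at least three in an $L^\infty$-metric cannot create positive scalar curvature. Cecchini, Frenck and Zeidler found counterexamples among spin manifolds. We prove the conjecture for all oriented totally non-spin manifolds of dimension at least five with torsion-free fundamental group. On spin manifolds with torsion-free fundamental group, new positive scalar curvature can arise only from the connective K-homology of the singular set. For point singularities we need no assumption on the fundamental group, and we determine exactly which spin or oriented totally non-spin manifolds of dimension at least five carry such metrics.

## 1. Introduction

How singular can a metric be without escaping the topological obstructions to positive scalar curvature ("psc")? We study this question for the following class of metrics. Throughout, $M$ is a closed connected manifold of dimension $n\ge3$, with fundamental group $\pi$ and classifying map $c\colon M\to B\pi$. We fix a closed submanifold $S\subset M$, possibly empty, whose components have codimension at least three.

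**Definition 1.1.** An *$S$-singular metric* is a smooth metric on $M\setminus S$ which lies between two positive constant multiples of a smooth metric on $M$. It is *psc* if its scalar curvature has a positive lower bound.

**Conjecture 1.2** (Schoen, see [LM, Conjecture 1.5]). *If $M$ has no smooth psc metric, then every $S$-singular metric with $\operatorname{scal}\ge0$ is Ricci-flat and extends smoothly, after a change of atlas along $S$.*

Li–Mantoulidis [LM] proved this for $n=3$, and Kazaras [K] proved Ricci-flatness on enlargeable $4$-manifolds. Cecchini–Frenck–Zeidler [CFZ] gave spin counterexamples for all $n\ge8$, as well as an index obstruction for finite $S$. Recently Wang–Wang–Xie [WWX] proved the conjecture for tori, and Ricci-flatness for enlargeable spin manifolds. They ask under which topological assumptions it holds in general. For the asymptotically flat analogue see [KWW].

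Recall that $M$ is *totally non-spin* if its universal cover is not spin.

**Theorem A.** *Let $M$ be oriented and totally non-spin, with $n\ge5$ and $\pi$ torsion-free. If $M$ has an $S$-singular metric with $\operatorname{scal}\ge0$, then $M$ has a smooth psc metric. In particular, Conjecture 1.2 holds for $M$.*

Let $h_*$ denote integral homology if $M$ is oriented, or connective real K-homology $ko_*$ if $M$ is spin. Let $h_n^+(B\pi)$ be the subgroup of classes represented by closed psc manifolds.

**Theorem B.** *Suppose that $M$ has an $S$-singular psc metric.*

1. *If $\pi$ is torsion-free, then $c_*[M]$ lies in the image of $h_n(S)\to h_n(B\pi)$.*
2. *Let $\pi$ be arbitrary. Suppose that it has an endomorphism $\omega$ with torsion-free image such that $B\omega\circ c$ and $c$ are homotopic on $S$. Then $c_*[M]\in h_n^+(B\pi)+\operatorname{im}h_n(S)$.*

The hypothesis of (2) holds with trivial $\omega$ if all loops in $S$ are contractible in $M$. The term $h_n(S)$ vanishes for integral homology. For $ko$ it cannot be dropped, by the examples of [CFZ]. For point singularities those examples turn out to be the only mechanism.

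**Theorem C.** *Let $n\ge5$, let $S$ be finite and non-empty, and let $\pi$ be arbitrary.*

1. *An oriented totally non-spin $M$ has an $S$-singular psc metric if and only if it has a smooth psc metric.*
2. *Let $M$ be spin, and let $B$ be a closed simply connected spin $n$-manifold with Hitchin invariant $\alpha(B)=-\alpha(M)$. Then $M$ has an $S$-singular psc metric if and only if $M\#B$ has a smooth psc metric.*

Thus point singularities never create psc on spin manifolds of dimension $n\ge5$ with $n\equiv3,5,6,7\bmod 8$. Among spin manifolds, the list of these dimensions in which [CFZ, Theorem A] produces point singularities is therefore complete. We also obtain rigidity.

**Theorem D.** *Let $M$ be oriented, $\pi$ torsion-free, and $c_*[M]\neq0$ in $H_n(B\pi;\mathbb Z)$. Then every $S$-singular metric with $\operatorname{scal}\ge0$ is the pull-back of the metric of a closed flat manifold by a homeomorphism which is a diffeomorphism off $S$.*

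We use the following two results without proof.

- **Stolz–Jung** ([St], [RS, Theorem 4.11], [F]). Let $n\ge5$. A spin manifold $M$ is psc if and only if $c_*[M]\in ko_n^+(B\pi)$. An oriented totally non-spin $M$ is psc if and only if $c_*[M]\in H_n^+(B\pi)$.
- **Dichotomy** ([WWX, §2], after [LM]). If an $S$-singular metric has $\operatorname{scal}\ge0$ and is not Ricci-flat, then $M$ has an $S$-singular psc metric.

**Remark 1.3.** For smooth metrics, OpenAI [O1] proved that psc forces $c_*[M]=0$ in rational homology; see also [A] on higher $\widehat A$-genera. The strategy of Proposition 2.3 and the use of a parameter manifold in Section 5 are those of [O1]. Stretching with a weight, and cutting off an exponentially small solution, appear in [O2]. Weighted blow-ups of singular sets were developed in [BW, BZ, KWW, WWX]. A rational statement says nothing about Theorem A when $c_*[M]$ is torsion. What we add is an integral vanishing theorem, its version relative to $S$, and a doubling argument.

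**Remark 1.4.** We do not settle Conjecture 1.2 in dimension four, for non-orientable manifolds, or for non-spin manifolds with spin universal cover, beyond what Theorem D gives. Groups with torsion are treated only as in Theorem B(2). We do not prove a converse to Theorem B when $\dim S>0$.

Sections 2 and 3 contain the deformations of metrics that we need. Section 4 proves the vanishing theorem, and Section 5 proves Theorem B(1). Section 6 proves Theorems B(2) and C, and Section 7 proves Theorems A and D.

## 2. Graph deformations

Auxiliary manifolds have no boundary, but need not be complete or connected. For a metric $g$ and a one-form $\xi$ put
$$\operatorname{div}_\xi X=\operatorname{div}X-\xi(X),\qquad \Delta_\xi=\operatorname{div}_\xi\nabla,\qquad P(g,\xi)=\operatorname{scal}_g+2\operatorname{div}\xi-|\xi|^2 .$$
For exact $\xi$ this is Perelman's weighted scalar curvature. Put $Q_g(\varphi)=\int(4|d\varphi|^2+\operatorname{scal}_g\varphi^2)$. We write $\mathcal L_g\ge V$ if $Q_g(\varphi)\ge\int V\varphi^2$ for all compactly supported $\varphi$. Integration by parts gives
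$$Q_g(\varphi)=\int\big(P(g,\xi)\varphi^2+|2d\varphi+\varphi\xi|^2\big).\tag{2.1}$$
So $P\ge V$ implies $\mathcal L_g\ge V$. Conversely, if $\mathcal L_g\ge V$ with $V$ smooth, there is $v>0$ with $-4\Delta v+\operatorname{scal}\,v\ge Vv$, by exhaustion and the Harnack inequality [FS]. Then $\xi=-2d\log v$ has $P\ge V$.

Comparing (2.1) for $\xi$ and $\xi-d\log w$, where $w>0$, gives
$$\int|2d\varphi+\varphi\xi|^2\ge\int\big(|d\log w|^2-2\Delta_\xi w/w\big)\varphi^2.\tag{2.2}$$
In dimension $m$, the metric $\tilde g=e^{2\psi}g$ and the function $\tilde\varphi=e^{(2-m)\psi/2}\varphi$ satisfy $\tilde\varphi^2\,d\mathrm{vol}_{\tilde g}=e^{2\psi}\varphi^2\,d\mathrm{vol}_g$ and
$$Q_{\tilde g}(\tilde\varphi)=Q_g(\varphi)+\int\big(4\varphi\langle d\varphi,d\psi\rangle-(m-2)|d\psi|^2\varphi^2\big).\tag{2.3}$$

Part (a) of the next lemma is a weighted form of the Schoen–Yau identity for Jang graphs [SY].

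**Lemma 2.1.** *Let $u$ be smooth and $\lambda>0$. Put $b=|du|$, $Z=\nabla u/\sqrt{\lambda^2+b^2}$, $q=|Z|$ and $H=\operatorname{div}_\xi Z$. Write $Z=q\nu$ where $b>0$. For $\rho$ as below, let $y=\sqrt{1-\rho}$, and let $g'\ge g$ be the smooth metric with inverse $g^{-1}-\rho\,\nu\otimes\nu$.*

(a) *If $\rho=sq^2$ with $s\in[0,1]$, and $\xi'=\xi-d\log y$, then*
$$P(g',\xi')\ge P(g,\xi)+s(H^2+2ZH)+|d\log y|_{g'}^2 .$$
*For $s=\lambda=1$ we have $g'=g+du^2$.*

(b) *If $\rho=q^a$ with $a\ge4$ even, then $|du|_{g'}\le\lambda\sqrt{a/2}$. There is a smooth $\xi'$, given by a universal formula in $g,\xi,u$, with*
$$P(g',\xi')\ge P(g,\xi)-2q^{a-1}(\nu H)_-+\tfrac1{3a}q^{a-2}H^2 .$$

*Proof.* By continuity we may work where $b>0$. Let $\top$ denote restriction to the level sets of $u$, let $A$ be their second fundamental form, and put $k=\operatorname{div}_\xi\nu$. The Gauss and Riccati equations give
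$$P(g,\xi)=P(g^\top,\xi^\top+d^\top\!\log b)-|d^\top\!\log b|^2-|A|^2-k^2-2\nu k .$$
Take $\xi'=\xi-d\log y+\vartheta\nu^\flat$. Passing to $(g',\xi')$ multiplies $b,\nu,A$ by $y$, preserves the first term, and replaces $k$ by $k'=yk+\nu y-y\vartheta$. In both cases $-d\log y/d\log b\in[0,1]$; in (b) this follows from $1-q^a\ge\frac a2q^{a-2}(1-q^2)$. Hence
$$P(g',\xi')-P(g,\xi)\ge|d^\top\!\log y|^2+N,\qquad N=k^2+2\nu k-k'^2-2y\,\nu k'.$$

For (a), take $\vartheta=0$. Using $y^2+sq^2=1$ and $H=qk+\nu q$, we get $N=s(H^2+2ZH)+s(\nu q)^2+(\nu y)^2$.

For (b), the gradient bound follows from $1-q^a\le\frac a2(1-q^2)$. Put $j=H/q$, $\delta=(k-j)/y$ and $\beta=y(1-\rho/a)$, so that $0\le1-\beta\le\rho$. Choose
$$\vartheta=y^{-2}\big((1-\beta-\rho)j+(\tfrac1a-\tfrac12)\nu\rho\big).$$
Then $\vartheta\nu^\flat$ is smooth across $b=0$, and $k'=\delta+(1-\rho/a)j$. We have $\nu\rho=-a\rho y\delta$, $\nu y=a\rho\delta/2$ and $\nu j=\nu H/q+jy\delta$. Substituting gives
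$$N=2(1-\beta)\frac{\nu H}q+\frac\rho a\Big(2-\frac\rho a\Big)j^2+(a-1)\rho\delta^2+2Bj\delta,$$
where $B=\rho(1+y^2)/a-(1-y)^2-\rho y^2$ satisfies $|B|\le\rho$. Minimizing over $\delta$ bounds the last three terms below by $\rho j^2\big(\frac{2-1/a}a-\frac1{a-1}\big)\ge\rho j^2/(3a)$. ∎

In the rest of this section $U$ covers a closed manifold. All data lie in $C_b^\infty$, meaning that all derivatives are bounded with respect to a lifted metric, and metrics are uniformly equivalent to a lifted one.

**Lemma 2.2.** *Let $H(x,t)$ lie in $C_b^\infty$ for $t$ in bounded intervals, with $\inf\partial_tH>0$. Then*
$$\operatorname{div}_\xi\big(\nabla u/\sqrt{\lambda^2+|du|^2}\big)=H(x,u)$$
*has a unique solution $u\in C_b^\infty$. It depends smoothly on parameters.*

*Proof.* Scale so that $\lambda=1$, and use the continuity method from the right-hand side $H=t$. The maximum principle, in the Omori–Yau form if $U$ is non-compact, gives uniqueness and a bound for $|u|$. It also shows that the linearization is invertible.

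For the gradient bound we follow Korevaar [Ko]. In the metric $g+du^2$, the function $y=(1+|du|_g^2)^{-1/2}$ satisfies $\Delta_\xi y\le Cy$, by the Jacobi equation and $\partial_tH\ge0$. Also $\Delta_\xi u=yH$. At a maximum of $Ku-\log y$ we get $0\ge-C+K^2(1-y^2)-Ky|H|$. For large $K$ this forces $y\ge\frac12$ there, which bounds $|du|$ everywhere. Higher estimates are standard [GT], and the implicit function theorem gives smooth dependence. ∎

**Proposition 2.3.** *Let $\dim U=n$, let $r_1,\dots,r_{\mathcal N}$ satisfy $|dr_i|_g\le1$, and let $L,\varepsilon>0$. There are $g'\ge g$, $\xi'$ and $u_1,\dots,u_{\mathcal N}$ with $|u_i-r_i|<L$, $|du_i|_{g'}\le\varepsilon$ and*
$$P(g',\xi')\ge P(g,\xi)-Cn(1+\log\mathcal N)^{3/2}L^{-2},$$
*where $C$ is absolute. The construction commutes with isometries and depends smoothly on parameters.*

*Proof.* We first halve all gradient bounds, moving each function by less than a given $D$. Let $a\ge4$ be the least even integer with $2^a\ge\mathcal N$. Put $\lambda=(2a)^{-1/2}$ and $\mu=3\pi^2a/(2D^2)$. The odd solution $\Phi$ of $\Phi'=\mu+\Phi^2/(6a)$ blows up at $\pm D$.

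Treat the functions in turn. For $r=r_i$, solve the equation of Lemma 2.2 with $H=\Phi(u-r)$ for the current metric and one-form. Comparison with $r\pm D'$, for $D'$ close to $D$, gives $|u-r|\le D'$. So $\Phi$ may be modified outside $[-D',D']$ to meet the hypotheses of that lemma. Now apply Lemma 2.1(b). In the new metric, and in all later ones, $|du|\le\frac12$.

We have $\nu H=\Phi'\cdot(b-\nu r)$, so $P$ can decrease only where $b<\nu r\le1$. There it decreases by at most
$$2q^{a-1}\,\nu r\,\big(\Phi'-\Phi^2/(6a)\big)=2\mu q^{a-1}\nu r .$$
If $q\le\frac12$, this is at most $4\mu2^{-a}$. Otherwise $\nu r>b>(6a)^{-1/2}$, and it is at most
$$10\mu\sqrt a\,\rho\,(\nu r)^2\le10\mu\sqrt a\,\rho\,g(\nu,\nu),$$
where $g$ is the initial metric. But $\rho\,g(\nu,\nu)$ is exactly the amount by which the trace of $g$ with respect to the current metric drops in this step. That trace starts at $n$. The total loss is therefore at most $\mu(4+10n\sqrt a)\le Cna^{3/2}D^{-2}$.

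Repeat this finitely often. In round $l=0,1,\dots$, apply it to $2^l$ times the current functions, with $D=(3/2)^lL/4$. The displacements sum to less than $L$, and the losses form a geometric series. ∎

## 3. Necks and shields

A *deformation* of $g$ is a smooth path of metrics $g_s\ge g$, $s\in[0,1]$, which starts at $g$ and is constant outside a compact set. We need the following standard fact ([T], [E, Appendix A]).

**(R)** Consider graphs over a fixed Riemannian $m$-manifold with uniformly bounded mean curvature. Their subgraphs are uniformly almost minimizing, so a subsequence converges in $L^1_{\rm loc}$ to an almost minimizing set. The boundaries converge locally in Hausdorff distance, and in $C^{1,\alpha}$ near regular points of the limit. The singular set of the limit is closed and has Hausdorff dimension at most $m-7$.

The next lemma is a smooth substitute for Gromov's $\mu$-bubbles.

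**Lemma 3.1.** *Let $h\colon U\to[-\infty,\infty]$ be continuous, and smooth on the relatively compact set $B=\{|h|<\infty\}$. Suppose that $P(g,\xi)\ge V$ on $U$ and $P(g,\xi)+h^2-2|dh|\ge V$ on $B$. Let $O$ be a neighborhood of $\overline B$ and $\eta>0$. For every $T\ge1$ there is a smooth function $u$ with the following properties, in the notation of Lemma 2.1(a) with $\lambda=1$.*

1. *$du$ has compact support in $O$. Outside $O$, $u<0$ where $h=\infty$, and $u>T$ where $h=-\infty$.*
2. *$P(g',\xi')\ge V-\eta+|d\log y|_{g'}^2$ for all $s\in[0,1]$.*
3. *$H$ is bounded independently of $T$. On $\{0\le u\le T\}$ it equals $\bar h+\delta u/T$, where the smooth function $\bar h$ and the constant $\delta$ do not depend on $T$.*

*Proof.* Let $\theta$ be smooth and odd, with $\theta(t)=t$ near $0$, $0\le\theta'\le\theta^2/t^2$, and $\theta(t)=\Lambda$ for large $t$. Here $\Lambda$ can be arbitrarily large. Then $\bar h=\theta(h)$ is smooth on $U$, and
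$$\bar h^2-2|d\bar h|\ge\min\{0,\,h^2-2|dh|\},\tag{3.1}$$
where the right side means $0$ off $B$.

Choose a compact smooth domain in $O$ containing $\overline B$ in its interior, and a collar $\mathcal C$ of its boundary which misses $\overline B$. Embed a neighborhood of this domain in a closed manifold. Extend $g,\xi,\bar h$, keeping $|\bar h|\le\Lambda$.

Take $\delta=\eta/(4\Lambda)$, which we may assume small. For large $K$, let $\beta$ be smooth with $\beta'>0$, with $\beta(t)=\delta t/T$ on $[0,T]$, and with $\beta'=K$ wherever $|\beta|\ge2\delta$. Solve $\operatorname{div}_\xi Z=H=\bar h+\beta(u)$ by Lemma 2.2. The maximum principle gives $|\beta(u)|\le\Lambda$.

Where $|\beta(u)|\le2\delta$, we have $H^2+2ZH\ge\bar h^2-2|d\bar h|-\eta$. Elsewhere
$$H^2+2ZH\ge-2q|d\bar h|+2Kq^2\ge-|d\bar h|^2/(2K)\ge-\eta$$
for large $K$. With (3.1) and Lemma 2.1(a), this gives (2) on the domain.

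It remains to cut off $u$. Near a point of $\mathcal C$ where $h=\infty$, compare $u$ with the hemisphere $v=\varrho-\sqrt{\varrho^2-d^2}$. Here $d$ is the distance from that point and $\varrho$ is small and fixed. The maximum of $u-v$ is interior, and there $\Lambda+\beta(u)\le C/\varrho$. So $\beta(u)\le-\Lambda/2$ near this part of $\mathcal C$, if $\Lambda$ was chosen large.

There we thus have $H=K(u-u_+)$ and $0\le u-u_+\le\Lambda/K$, with $u_+=\beta^{-1}(-\Lambda)$. Let $K\to\infty$ with $T$ fixed. By (R), $u-u_+\to0$ in $C^{1,\alpha}$, so the equation is uniformly elliptic. Exponential barriers give $u-u_+=O(e^{-\kappa\sqrt K})$ on $\mathcal C$ for some $\kappa>0$. By Schauder estimates, all derivatives tend to zero. The same holds where $h=-\infty$, with $u_-=\beta^{-1}(\Lambda)$.

Interpolate on $\mathcal C$ between $u$ and $u_\pm$, and extend by these constants. On $\mathcal C$, the new $H$ and $ZH$ tend to zero. So (1)–(3) hold for large $K$. ∎

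**Lemma 3.2.** *Let $w\colon U\to[1,\infty)$ be smooth and proper, and let $0<\alpha<\alpha'$. Suppose that $w^{2\alpha}g$ is complete and $\mathcal L_g\ge V+\alpha'^2|d\log w|^2$. For all $c_1,\eta>0$ there is $c_2$ with the following property. For every $\varepsilon>0$ there are*

- *a deformation $g_s$, supported in $\{c_1<w<c_2\}$, with $\mathcal L_{g_s}\ge V-\eta$;*
- *a smooth $\sigma\colon U\to[0,1]$, equal to $0$ on $\{w\le c_1\}$ and to $1$ on $\{w\ge c_2\}$, with $|d\sigma|_{g_1}\le\varepsilon$.*

*Proof.* Choose $\xi$ with $P\ge V+\alpha'^2|d\log w|^2$. Choose $\kappa,\tau>0$ with $8\kappa^2=\eta$ and $(\alpha/\alpha')^2(1+\tau)+2\tau\le1$. For a large constant $w_*$ put
$$h_0=\kappa\big((w/w_*)^\alpha-(w_*/w)^\alpha\big),\qquad\text{so that}\qquad|dh_0|=\alpha\sqrt{h_0^2+4\kappa^2}\,|d\log w|.$$
There is a smooth $\vartheta\colon U\to[0,1]$ with compact support in $\{w>c_1\}$, equal to $1$ where $\tau h_0^2\le4\kappa^2$, and with $|d\vartheta|\le\tau|h_0|$. Indeed, near $\{w=c_1\}$ a fixed cutoff works once $w_*$ is large, and for large $w$ we use completeness. Then $h=h_0/\vartheta$ satisfies
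$$2|dh|\le2\alpha\sqrt{(1+\tau)h^2+4\kappa^2}\,|d\log w|+2\tau h^2\le\alpha'^2|d\log w|^2+h^2+4\kappa^2 .$$
Apply Lemma 3.1 with a relatively compact $O$ whose closure lies in $\{w>c_1\}$. Let $\sigma$ be a fixed cutoff function of $u/T$, with $T$ large. ∎

Now let $g$ be an $S$-singular metric, $r$ the distance to $S\ne\emptyset$, and $\beta=n/(n+1)$. Choose a smooth $f$ on $M\setminus S$ comparable to $r^{-2-\beta}$, and put $w_0=(1-\Delta_g)^{-1}f$. The Green function is comparable to $\operatorname{dist}^{2-n}$ [LSW]. Since $2+\beta<3$, the integral of $f$ over any ball of radius $t$ is at most $Ct^{n-2-\beta}$. Summing over dyadic shells gives
$$C^{-1}r^{-\beta}\le w_0\le Cr^{-\beta},\qquad-\Delta w_0\ge f/2-C.\tag{3.2}$$

**Proposition 3.3.** *Let $g$ be an $S$-singular psc metric, and let $\bar g\le g$ be smooth on $M$. There is $p>0$ with the following property. For every tubular neighborhood $\mathcal T$ of $S$ and every $\varepsilon>0$, there are a metric $g_\varepsilon\ge\bar g$ on $M\setminus S$ and a smooth $\sigma\colon M\to[0,1]$ such that*

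- *$\mathcal L_{g_\varepsilon}\ge p$;*
- *$\sigma$ is supported in $\mathcal T$ and equals $1$ near $S$;*
- *$|d\sigma|_{g_\varepsilon}\le\varepsilon$, and $g_\varepsilon\ge\varepsilon^{-2}\bar g$ on $\operatorname{supp}\sigma$.*

*Proof.* If $S=\emptyset$, take $\sigma=0$. Otherwise put $w=1+\kappa w_0$ and $\tilde g=w^{2/n}g$. By (2.2) with $\xi=0$, by (2.3), and by an integration by parts,
$$\mathcal L_{\tilde g}\ge w^{-2/n}\Big(\inf\operatorname{scal}_g-\big(2+\tfrac2n\big)\frac{\Delta_gw}w\Big)+\Big(1+\frac{n+2}{n^2}\Big)|d\log w|_{\tilde g}^2 .$$
For small $\kappa$, (3.2) bounds the first bracket below by a positive multiple of $r^{-2}$. So for some $p>0$ and $\alpha'>1$,
$$\mathcal L_{\tilde g}\ge2p+\alpha'^2|d\log w|^2_{\tilde g}.\tag{3.3}$$
The metric $w^2\tilde g$ is complete, because $w^{1+1/n}\ge r^{-1}/C$. Apply Lemma 3.2 with $\alpha=1$, $\eta=p$ and $c_1$ large. ∎

## 4. Vanishing for slowly varying maps

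**Proposition 4.1.** *Let $(Y,*)$ be a finite pointed simplicial complex, $m\ge1$ and $p>0$. There is $\varepsilon>0$ with the following property. Let $U$ be an oriented, respectively spin, Riemannian $m$-manifold with $\mathcal L\ge p$. If $F\colon U\to Y\setminus\{*\}$ is proper and locally $\varepsilon$-Lipschitz, then $F_*[U]=0$ in $\tilde h_m(Y)$.*

We will push $F$ off the cells of dimension at least $m$ while keeping its Lipschitz constant small. The following lemma does this for one cell.

**Lemma 4.2.** *For $d\ge m\ge0$ there are constants $A,R$ with the following property. Let $\dim U=m$ and $\mathcal L_g\ge V+A\varepsilon^2$, with $V\ge0$ smooth and $\varepsilon>0$. Let $F$ be a smooth map from an open subset of $U$ to $\mathbb R^d$, with $|dF|\le\varepsilon$ and $F^{-1}(\overline B_R)$ compact. Then there are*

- *a deformation $g_s$, supported in $F^{-1}(B_R)$, with $\mathcal L_{g_s}\ge V$;*
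- *a smooth map $\hat F$, equal to $F$ outside a compact subset of $F^{-1}(B_R)$, with $|d\hat F|_{g_1}\le A\varepsilon$ and $|\hat F|\ge1$.*

*Proof.* We use induction on $m$. For $m=0$ the hypothesis forces $U=\emptyset$. Let $A',R'$ be constants for $(m-1,d-1)$, rescaled so that the conclusion reads $|\hat F|\ge2$. Put $R''=R'+2$ and $R=R''+6$. Write $F=(F^1,F')\in\mathbb R\times\mathbb R^{d-1}$. Below, $A_1,A_2$ differ from $A$ by constants depending only on $m,d$.

*Step 1: a long neck.* Choose a smooth $r\colon\mathbb R^d\to\mathbb R$ which equals $x^1$ on $W=\{|x^1|\le3,\ |x'|\le R''+1\}$ and equals $3$ outside $B_{R-1}$. Extend $r(F)$ to $U$ by the value $3$. Put $C_1=\pi\sup|dr|$, and
$$h=C_1\varepsilon\tan\big(\pi r(F)/2\big)\quad\text{on }\{|r(F)|<1\},$$
with $h=\pm\infty$ elsewhere according to the sign of $r(F)$. Then $h^2-2|dh|\ge-C_1^2\varepsilon^2$.

Choose $\xi$ with $P\ge V+A\varepsilon^2$, and apply Lemma 3.1 with $O=\{|r(F)|<2\}$. We obtain $u_T$ and a deformation from $g$ to $g_T=g+du_T^2$. By (2.1) and Lemma 3.1(2),
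$$Q_{g_T}(\varphi)\ge\int\Big((V+A_1\varepsilon^2)\varphi^2+\tfrac12|2d\varphi+\varphi\xi|^2\Big).\tag{4.1}$$

Choose $t_T\in[T/3,2T/3]$ such that $\{|u_T-t_T|\le\sqrt T\}$ has $g$-volume $O(T^{-1/2})$. Put $t=u_T-t_T$. By (R), along a subsequence the graphs of $t$ converge to a cylinder $\Sigma\times\mathbb R$ with $\Sigma\subset\overline O$ compact. Its singular part $\Sigma_{\rm s}\subset\Sigma$ has dimension at most $m-8$. Over the regular part $\Sigma_{\rm r}$ the convergence is locally smooth, by Lemma 3.1(3) and Schauder estimates. If $\Sigma_{\rm s}=\emptyset$, take $w=1$, $\psi=0$ and $G=F'$ in what follows.

*Step 2: room near $\Sigma_{\rm s}$.* For each $l\ge1$, cover $\Sigma_{\rm s}$ by finitely many small balls $B(x_j,r_j)$ centered on it, with $\sum r_j^{m-7}\le2^{-l}$. Let $f_j$ be $\operatorname{dist}(\cdot,x_j)^{4-m}$, cut off at a small fixed radius. Summing over all balls of all these covers, put
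$$w=1+\kappa\sum_jr_j^{m-7}f_j .$$
This is smooth off $\Sigma_{\rm s}$, and at least $\kappa r_j^{-3}/C$ on $B(x_j,2r_j)$. So $w$ is proper on $\Sigma_{\rm r}$, and $w^{2\alpha}g$ is complete on $\Sigma_{\rm r}$ for $\alpha=2/5$.

The graphs have bounded mean curvature, and $g$ has trace at least $m-1$ on their tangent spaces. Computing with the Hessian of $f_j$, we get in the metric $g_T$, uniformly in $T$,
$$\Delta_\xi f_j\le-C^{-1}f_j^{1+2/(m-4)}+C .$$
By Jensen's inequality, $-2\Delta_\xi w/w\ge\Theta(w)-C\kappa$, where $\Theta\ge0$ and $\Theta(w)\to\infty$ as $w\to\infty$.

Since $m-8<d-1$, there is a point $z\in B_1\subset\mathbb R^{d-1}$ outside $F'(\Sigma_{\rm s})$. Choose a smooth $\Pi\colon\mathbb R^{d-1}\setminus\{z\}\to\mathbb R^{d-1}\setminus\overline B_{R'}$ which is the identity outside $B_{R'+1}$ and maps $B_{R''}\setminus\{z\}$ into $B_{R''}$. Choose $\Lambda\ge1$ with $|d(\Pi F')|_g\le\Lambda\varepsilon$ near $\Sigma_{\rm s}$.

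Let $\psi\ge0$ be a non-decreasing function of $w$ which vanishes for $w\le c_0$, equals $\log\Lambda$ for $w\ge c_1$, and satisfies $|d\psi|\le\tau|d\log w|$. The extra terms in (2.3) are at least
$$-\tau|2d\varphi+\varphi\xi|^2-C\tau(|d\log w|^2+1)\varphi^2 .$$
Take $\kappa$ and $\tau$ small. Then take $c_0$ so large that $\Theta/3\ge\Lambda^2(V+A_1\varepsilon^2)$ on $\{w\ge c_0\}$. By (4.1), (2.2) and (2.3), for all $s\in[0,1]$,
$$\mathcal L_{e^{2s\psi}g_T}\ge V+A_2\varepsilon^2+\tfrac13|d\log w|^2_{e^{2s\psi}g_T}\quad\text{on }U\setminus\Sigma_{\rm s}.\tag{4.2}$$
Since $\Sigma_{\rm s}$ has zero capacity, it suffices throughout to use test functions supported away from it.

*Step 3: induction.* Over $\Sigma_{\rm r}$, the metrics $e^{2\psi}g_T$ converge to $\gamma+e^{2\psi}dt^2$, where $\gamma=e^{2\psi}g|_{\Sigma_{\rm r}}$. For any metric $\gamma_*$ on $\Sigma_{\rm r}$,
$$Q_{\gamma_*+e^{2\psi}dt^2}(e^{-\psi/2}\varphi)=\iint\Big(4|d_\Sigma\varphi|^2+(\operatorname{scal}_{\gamma_*}-|d\psi|^2_{\gamma_*})\varphi^2+4e^{-2\psi}\varphi_t^2\Big)\,d\mathrm{vol}_{\gamma_*}dt.\tag{4.3}$$
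Pass to the limit in (4.2), and use test functions that vary slowly in $t$. This gives
$$\mathcal L_\gamma\ge V_1+(A_2-1)\varepsilon^2+\tfrac14|d\log w|^2_\gamma,\qquad V_1=V+\varepsilon^2+\tfrac1{12}|d\log w|_\gamma^2+|d\psi|_\gamma^2 .$$

Apply Lemma 3.2 on $\Sigma_{\rm r}$ with $\alpha=\frac25$, $\alpha'=\frac12$, $\eta=\varepsilon^2$ and this $c_1$. Put $G=F'+\sigma\cdot(\Pi F'-F')$. In the new metric $|dG|\le(2R''+1)\varepsilon$, and $G^{-1}(\overline B_{R'})$ is compact in $\Sigma_{\rm r}$. So for large $A$ the induction hypothesis applies to $G$.

Altogether we get a deformation $\gamma_s$ of $\gamma$ with $\mathcal L_{\gamma_s}\ge V_1$, and a map $\hat G$ with $|\hat G|\ge2$ and $|d\hat G|_{\gamma_1}\le A'(2R''+1)\varepsilon$. The difference $D=\hat G-F'$ vanishes where $|F'|\ge R'+1$, and equals $\Pi F'-F'$ near $\Sigma_{\rm s}$. Extend $D$ smoothly to a neighborhood of $\Sigma$ in $U$. Keep the same formula near $\Sigma_{\rm s}$, and keep $D=0$ where $|F'|\ge R''$.

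*Step 4: insertion into the neck.* We choose a large compact domain $\Sigma_0\subset\Sigma_{\rm r}$, then a large $\ell$, and finally a large $T$. Identify the part of $\{|t|\le2\ell\}$ near $\Sigma_0$ with $\Sigma_0\times[-2\ell,2\ell]$. Let $\chi$ be a cutoff function supported in $(-1,1)$ and equal to $1$ on $[-\frac12,\frac12]$. Put
$$\hat g_s=e^{2\psi}g_T+(\gamma_{s\chi(t/\ell)}-\gamma).$$
Apply (4.3) slice by slice, using $|d\psi|_{\gamma_s}\le|d\psi|_\gamma$. On $\Sigma_0\times(-2\ell,2\ell)$ we obtain, up to an error that tends to zero as $T\to\infty$,
$$\mathcal L_{\hat g_s}\ge V+\varepsilon^2+\tfrac1{12}|d\log w|_\gamma^2-O(1/\ell).$$

Choose $\chi_1^2+\chi_2^2=1$, with $\chi_1$ supported inside this region and equal to $1$ on the support of the added tensor. If $\Sigma_0$ is large, we can take functions of $\log w$ and $t/\ell$ with
$$4(|d\chi_1|^2+|d\chi_2|^2)\le\tfrac1{12}|d\log w|^2+O(\ell^{-2}).$$
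Now $Q(\varphi)=Q(\chi_1\varphi)+Q(\chi_2\varphi)-4\int(|d\chi_1|^2+|d\chi_2|^2)\varphi^2$, and (4.2) applies to $\chi_2\varphi$. Hence $\mathcal L_{\hat g_s}\ge V$. The required deformation runs from $g$ to $g_T$, then to $e^{2\psi}g_T$, and then to $\hat g_1$.

Let $\zeta$ be a cutoff function supported inside $W$ and equal to $1$ on $\{|x^1|\le2,\ |x'|\le R''\}$. Let $\theta$ decrease from $2$ to $-2$ on $[-\frac14,\frac14]$ and be locally constant elsewhere. Define
$$\hat F^1=F^1+\zeta(F)\big(\theta(t/\ell)-F^1\big),\qquad\hat F'=F'+\chi(2t/\ell)D .$$
For large $\ell$ and $T$, $|d\hat F|_{\hat g_1}$ is at most $\varepsilon$ times a constant depending only on $m,d$.

Suppose that $|\hat F|<1$ at some point. Then $|F'|<R''$ there. If $|F^1|\ge2$, then either $\zeta(F)=0$, or $\theta(t/\ell)=2\operatorname{sign}F^1$ by Lemma 3.1(1). In both cases $|\hat F^1|\ge2$. Hence $|F^1|<2$, so $\hat F^1=\theta(t/\ell)$ and $|t|<\ell/4$. For large $T$ the point is then close to $\Sigma$, and $|\hat F'|=|F'+D|>1$. This is a contradiction. ∎

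*Proof of Proposition 4.1.* Consider a top cell of $Y$ of dimension $d\ge m$, and rescale a ball in its interior to $B_{R+1}$. Smooth $F$ over this ball and apply Lemma 4.2. On $F^{-1}(\overline B_R)$, compose $\hat F$ with the projection to $\overline B_R$. Then retract the cell minus $B_1$ radially onto its boundary, and discard the preimage of $*$.

This removes the cell and preserves the class of $F$. It multiplies $\varepsilon$ by a constant and lowers $p$ by $C\varepsilon^2$. After finitely many steps we may assume $\dim Y<m$. This finishes the oriented case.

In the spin case, $\widetilde{ko}_m(Y)\to\widetilde{KO}_m(Y)$ is now injective. Indeed, the cofiber of $ko\to KO$ has homotopy only in negative degrees, so its $(m+1)$-st homology of $Y$ vanishes. To show vanishing in $KO$ we use a Callias operator, as in [CZ].

Let $Y^*$ be a Spanier–Whitehead dual of $Y$, with duality map $Y\wedge Y^*\to S^{8j}$. Write the pull-back of the Bott class as $[\mathcal E]-[\mathbb R^l]$, with $\mathcal E$ trivialized near $\{*\}\times Y^*$. Slant product with this class embeds $\widetilde{KO}_m(Y)$ in $KO^{-m}(Y^*)$.

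Compose $F$ with a self-map of $Y$, homotopic to the identity, which collapses a neighborhood of $*$. Then there is a smooth $\varrho\colon U\to[0,2]$ with $|d\varrho|\le C\varepsilon$ which vanishes near the closure of $\{F\ne*\}$ and equals $2$ outside a compact set. Choose $\xi$ with $P\ge p$. Double a compact domain containing $\{\varrho<2\}$ in its interior. Extend $F$ by $*$, $\varrho$ by $2$, and $g,\xi$ arbitrarily.

By the family index theorem [AS], the image of $F_*[U]$ is the index of the $\mathrm{Cl}_m$-linear Dirac operators $\mathcal D_x$, $x\in Y^*$, on the double, twisted by the graded bundles $F^*\mathcal E_x\oplus\mathbb R^l$. Represent $\mathcal E$ by Lipschitz projections and smooth their pull-backs. The twisting curvature is then $O(\varepsilon^2)$.

Where $\varrho>0$, the trivialization gives an odd symmetry $J$ anticommuting with $\mathcal D_x$. Truncate $C\varepsilon\tan(\pi\varrho/2)$ as in (3.1). We get a function $\psi$ which vanishes where $\varrho=0$, satisfies $\psi^2-|d\psi|\ge-C\varepsilon^2$, and equals an arbitrarily large constant on $\{\varrho\ge1\}$. The Lichnerowicz formula, Kato's inequality and (2.1) give
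$$\|(\mathcal D_x+\psi J)\phi\|^2\ge\int\big(\tfrac14P-C\varepsilon^2+\psi^2-|d\psi|\big)|\phi|^2 .$$
For small $\varepsilon$ the bracket is positive everywhere. So the family index vanishes. ∎

## 5. Torsion-free fundamental groups

Theorem B(1) is a special case of the following.

**Theorem 5.1.** *Suppose that $M$ has an $S$-singular psc metric. Let $\Gamma$ be torsion-free and let $c'\colon M\to B\Gamma$ be any map. Then $c'_*[M]$ lies in the image of $h_n(S)$.*

*Proof.* We may assume that $\pi\to\Gamma$ is onto. Fix $\bar g$, $p$ and a closed tubular neighborhood $\mathcal T$ as in Proposition 3.3. Let $\tilde M$ be the $\Gamma$-cover, $d$ its $\bar g$-distance, and $o\in\tilde M$. For $R\ge1$, at most $e^{CR}$ elements satisfy $d(o,\gamma o)\le R$. Let $L\ge\max\{1,\operatorname{diam}M\}$. Constants $C$ do not depend on $L$ or $\varepsilon$.

*Step 1: a parameter space.* Let $\mathcal P$ be the simplicial complex whose simplices are the subsets of $\Gamma$ with $d(\gamma o,\gamma'o)\le20L$ for all pairs. As $\Gamma$ is torsion-free, it acts freely on $\mathcal P$. So $K=\mathcal P/\Gamma$ is a compact polyhedron, of dimension at most $e^{CL}$.

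Embed $K$ in $\mathbb R^k$, $k=2\dim K+1$, and let $N$ be a compact smooth neighborhood retracting onto $K$. Let $\tilde N\supset\mathcal P$ be the induced $\Gamma$-cover, with equivariant retraction $\mathrm{pr}\colon\tilde N\to\mathcal P$.

Using a fine triangulation, cover $N$ by open sets $O_0,\dots,O_k$, each a finite disjoint union of small simply connected sets. If these are small enough, there is a locally constant equivariant map $\gamma_j$ from the preimage of $O_j$ to $\Gamma$ such that $\mathrm{pr}(x)$ lies in the open star of $\gamma_j(x)$. Choose smooth $\chi_j\colon N\to[0,1]$ supported in $O_j$ with $\max_j\chi_j=1$.

*Step 2: stretching.* Choose a smooth $r\ge0$ on $\tilde M$ with support in $B(o,10L)$, with $|dr|_{\bar g}\le1$, and with $r\ge3L$ on $\overline B(o,L)$. Put $r_\gamma(z)=r(\gamma^{-1}z)$. On $\tilde M\times\tilde N$ consider the $\Gamma$-invariant functions
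$$r_{j,\delta}(z,x)=\chi_j(x)\,r_{\gamma_j(x)\delta}(z),\qquad0\le j\le k,\quad d(o,\delta o)\le31L .$$
There are $\mathcal N\le e^{CL}$ of them. So the loss in Proposition 2.3 is $O(L^{-1/2})$. We fix $L$ so that it is at most $p/4$.

For $\varepsilon>0$, take $g_\varepsilon$ and $\sigma$ from Proposition 3.3, and $\xi$ with $P(g_\varepsilon,\xi)\ge p$. Alter $g_\varepsilon$ and $\xi$ near $S$, inside $\{\sigma=1\}$, so that they are smooth on $M$ and the lower bounds for $g_\varepsilon$ persist. For each $x\in\tilde N$, apply Proposition 2.3 on $\tilde M$ to the functions $r_{j,\delta}(\cdot,x)$. We obtain smooth equivariant families $g_x$, $\xi_x$ and $u_{j,\delta}(\cdot,x)$.

Give $E=(\tilde M\times\operatorname{int}\tilde N)/\Gamma$ the metric $G=g_x+\lambda^2|dx|^2$. Its tangent bundle is $TM\oplus\mathbb R^k$, so it is oriented, respectively spin. On any given compact set, for large $\lambda$, we have $|du_{j,\delta}|_G\le2\varepsilon$, and $P(G,\xi_x)\ge p/2$ where $\sigma<1$.

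*Step 3: a slowly varying map.* For $s\in[0,1]$ put
$$t^s_\gamma(z,x)=s\,r_\gamma(z)+(1-s)\sum_{\gamma_j(x)\delta=\gamma}(u_{j,\delta}(z,x)-L)_+ .$$
A term of the sum vanishes where $\chi_j(x)=0$, so these functions are continuous. If $t^s_\gamma>0$, then $d(z,\gamma o)<10L$. So wherever they do not all vanish, the normalized weights define a point $f^s(z,x)\in\mathcal P$. The map $f^1$ depends only on $z$. It descends to $\bar f\colon M\to K$, whose composition with $K\to B\Gamma$ is homotopic to $c'$.

Fix $\delta_0>0$ so small that the closed $\delta_0$-neighborhood of $K$ lies in $\operatorname{int}N$. We also require that $\mathrm{pr}(x)$ and $x'\in\mathcal P$ share an open star whenever $\operatorname{dist}(x,x')\le\delta_0$.

Suppose that $\operatorname{dist}(x,f^s(z,x))\le\delta_0$. The common vertex $v$ satisfies $d(z,vo)<10L$, and $d(vo,\gamma_j(x)o)\le20L$ whenever $\gamma_j(x)$ is defined. Hence $d(z,\gamma_j(x)o)\le30L$. Taking $j$ with $\chi_j(x)=1$ and $\gamma o$ nearest to $z$, we find $t_\gamma^s\ge L$. So such pairs $(z,x)$ form a compact subset of $E$, contained in one that is independent of $\varepsilon$, and $\sum_\gamma t^s_\gamma\ge L$ on it.

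Let $Y$ be the $k$-fold suspension of the mapping cone of $\bar f\colon\mathcal T_+\to K_+$. Write $f=f^s$ with $s=\min\{1,2\sigma(z)\}$. Define $F\colon E\to Y$ by
$$F(z,x)=\begin{cases}\big((x-f)/\delta_0,\ f\big)&\text{if }\sigma(z)\le\frac12,\\ \big((x-f)/\delta_0,\ [z,2\sigma(z)-1]\big)&\text{if }\sigma(z)\ge\frac12,\end{cases}$$
where $\operatorname{dist}(x,f)<\delta_0$, and by $F=*$ elsewhere. Here points are projected to the quotients by $\Gamma$, and the cone point has cone coordinate $1$. By the preceding paragraph, $F$ is continuous and equals $*$ outside a compact set. It also equals $*$ where $\sigma=1$.

Locally, $F$ is a fixed Lipschitz expression in $x$, the $u_{j,\delta}$, $\sigma$, and, only on $\operatorname{supp}\sigma$, the point $z$. Since $g_x\ge\varepsilon^{-2}\bar g$ there, for large $\lambda$ the map $F$ is locally $C(L)\varepsilon$-Lipschitz. The space $Y$ does not depend on $\varepsilon$. Replace it by a finite simplicial complex using a Lipschitz pointed homotopy equivalence. For small $\varepsilon$, Proposition 4.1 applied to $\{F\ne*\}$ gives $F_*[E]=0$.

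*Step 4: the class of $F$.* Deform $s$ to $1$, and then $\sigma$ to $0$. This is a compactly supported homotopy. At its end, $\{F\neq*\}$ is identified with $M\times B_1^k$ by $(z,(x-f^1(z))/\delta_0)$. This identification respects orientations and spin structures, as one sees after smoothing $f^1$ in $\tilde N$. So $F_*[E]$ is the suspension of the image of $\bar f_*[M]$ in the homology of the mapping cone. By exactness, $\bar f_*[M]$ comes from $h_n(\mathcal T)=h_n(S)$. ∎

## 6. Doubling and point singularities

**Proposition 6.1.** *Suppose that $M$ has an $S$-singular psc metric, with $S\neq\emptyset$, and let $\mathcal T$ be a tubular neighborhood of $S$. There is a compact smooth domain $\Omega\subset M\setminus S$, containing $M\setminus\mathcal T$ in its interior, whose double admits psc.*

*Proof.* Apply Lemma 3.2 to (3.3), with $c_1$ large and fixed. We get metrics $g_\varepsilon$ with $\mathcal L\ge p$ and functions $\sigma$ with $|d\sigma|\le\varepsilon$. The metrics do not depend on $\varepsilon$ outside $\{c_1<w<c_2\}$. Choose regular values $a_1<c_1$ and $a_2>c_2$ of $w$, with $\{w\ge a_1\}\subset\mathcal T$.

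Fix a smooth $f\ge0$, compactly supported in the unchanged region, which equals $1$ near $\{w=a_1\}\cup\{w=a_2\}$. On a fixed large connected compact domain, solve
$$(-4\Delta+\operatorname{scal}-p/2)v=f$$
with Dirichlet boundary values. Then $v>0$ in the interior, $\|v\|_{L^2}\le C$, and $\xi=-2d\log v$ has $P\ge p/2$. Near the two level sets, $v$ is bounded below by a local Dirichlet solution, and bounded in $C^1$ by interior estimates. These bounds do not depend on $\varepsilon$.

Minimize $\int_{\partial\Omega'}v^2-\varepsilon\int_{\Omega'}v^2$ over sets of finite perimeter with $\{w\le a_1\}\subset\Omega'\subset\{w\le a_2\}$. Since $\int|d\sigma|v^2\le C\varepsilon$, the coarea formula shows that the minimizer has weighted perimeter $O(\varepsilon)$. Near the smooth obstacles it is almost minimizing with uniform constants. By the lower density estimate, its boundary misses the obstacles for small $\varepsilon$. So the regular part of $\partial\Omega'$ has $\operatorname{div}_\xi\nu=\varepsilon$. Equivalently, its mean curvature in the metric $v^{4/(n-1)}g_\varepsilon$ has a positive lower bound.

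We smooth $\partial\Omega'$ by Gromov's argument [G], working in this conformal metric. Let $d$ be the distance to $\partial\Omega'$ inside $\Omega'$. Nearest points are regular, because their tangent cones lie in half-spaces. By the Riccati equation, $-\operatorname{tr}\nabla^2d$ has a positive lower bound almost everywhere on $\{t_0<d<2t_0\}$, for small $t_0$. Also $\nabla^2d\le C/t_0$ there. So for large $K$, the semiconvex function $e^{-Kd}$ has Hessian with uniformly positive trace on every hyperplane. This condition is convex and survives smoothing [Wu]. A regular level set of the smoothed function bounds a domain $\Omega$ with $\operatorname{div}_\xi\nu>0$ on $\partial\Omega$.

Let $H$ be the mean curvature of $\partial\Omega$ in $g_\varepsilon$. Keeping the boundary term in (2.1) gives
$$\int_\Omega(4|d\varphi|^2+\operatorname{scal}\varphi^2)+2\int_{\partial\Omega}H\varphi^2\ge\frac p2\int_\Omega\varphi^2$$
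for all smooth $\varphi$ on $\Omega$. Since $4\le4(n-1)/(n-2)$, a conformal change yields a psc metric on $\Omega$ with minimal boundary. Its double then admits psc [GL1, BH]. ∎

*Proof of Theorem B(2).* If $S=\emptyset$, then $c_*[M]\in h_n^+(B\pi)$. Otherwise, homotope $B\omega\circ c$ to a map $c'$ which equals $c$ on $\mathcal T$. Map the two halves of the double of $\Omega$ to $B\pi$ by $c$ and $c'$. As these maps agree on $M\setminus\Omega$, the double is bordant to $(M,c)\sqcup(-M,c')$. Hence $c_*[M]-c'_*[M]\in h_n^+(B\pi)$.

Up to homotopy, $c'$ factors through $B(\operatorname{im}\omega)$. By Theorem 5.1, $c'_*[M]=(c'|_S)_*x=(c|_S)_*x$ for some $x\in h_n(S)$. ∎

*Proof of Theorem C.* Take $\omega$ trivial. Part (1) follows from Theorem B(2) and the Stolz–Jung theorem.

For (2), suppose that $M$ has an $S$-singular psc metric. Then $c_*[M]-x\in ko_n^+(B\pi)$ for some $x\in ko_n(\mathrm{pt})$. Spin psc manifolds have $\alpha=0$, so $x=\alpha(M)$. Thus $c_*[M]-x$ is the class of $M\#B$, which is psc by the Stolz–Jung theorem.

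Conversely, suppose that $M\#B$ is psc. By [CFZ, Proposition 2.1], $-B$ has a psc metric with one point singularity. The manifold $M$ is spin bordant over $B\pi$ to $(M\#B)\sqcup(-B)$. It is therefore obtained from this union by surgeries of codimension at least three [RS]. These can avoid the singular point, and they preserve psc [GL2]. A diffeomorphism moves the singular point into $S$. ∎

## 7. The Ricci-flat case

For an $S$-singular metric $g$, let $d_g$ be the completion of the length metric of $M\setminus S$. It is a metric on $M$, bi-Lipschitz to a smooth one. The use of the refined Kato inequality below follows [WWX].

**Proposition 7.1.** *If $g$ is Ricci-flat, then the universal cover of $(M,d_g)$ is isometric to $X\times\mathbb R^k$ with $X$ compact. Moreover, $\pi$ has a finite normal subgroup whose quotient is virtually $\mathbb Z^k$.*

*Proof.* By Mondino–Wei [MW, Theorem 1.3], this holds for compact $\mathrm{RCD}(0,n)$ spaces. We may assume $S\ne\emptyset$. Honda [H, Corollary 3.10] shows that a compact space which is Riemannian with $\operatorname{Ric}\ge0$ off a closed null set is $\mathrm{RCD}(0,n)$ under the following conditions.

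1. The Sobolev-to-Lipschitz property holds, and $H^1\subset L^2$ is compact.
2. There are cutoff functions $\phi_i$ exhausting the regular set, with $\sup_i\int|\Delta\phi_i|<\infty$.
3. Eigenfunctions are Lipschitz.

Condition (1) is immediate from the definition of $d_g$ and uniform equivalence.

For (2), take $\phi_i=\chi(w_0/i)$, with $w_0$ as in (3.2) and $\chi$ a cutoff function equal to $1$ near $0$ and supported in $[0,1)$. We have $\Delta w_0\in L^1$. Testing against $(i-w_0)_+$ gives $\int_{\{w_0<i\}}|dw_0|^2\le Ci$. Hence $\int|\Delta\phi_i|$ is bounded.

For (3), let $\Delta u=-\lambda u$. Then $u$ is bounded [GT], and $ue^{\sqrt\lambda t}$ is harmonic on the Ricci-flat manifold $(M\setminus S)\times\mathbb R$. The Cheng–Yau estimate gives $|du|\le C/r$. Put $s=(n-1)/n$. By Bochner's formula and the refined Kato inequality, $v=(|du|^2+\lambda u^2)^{s/2}$ satisfies $\Delta v+s^2\lambda v\ge0$ weakly off $S$.

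We have $v\le Cr^{-s}$ with $s<\beta$. By (3.2), $w_0$ is a supersolution of the same equation near $S$. So for $\delta>0$, the function $(v-\delta w_0)_+$ vanishes near $S$ and is a weak subsolution on a fixed neighborhood of $S$. Moser iteration bounds it by $C\|v\|_{L^2}$, independently of $\delta$. Hence $|du|$ is bounded. ∎

*Proof of Theorem D.* Since $H_n(S)=0$, Theorem B(1) shows that $M$ has no $S$-singular psc metric. By the dichotomy, the given metric is Ricci-flat. By Proposition 7.1, the torsion-free group $\pi$ is virtually $\mathbb Z^k$, so it has cohomological dimension $k$. As $H_n(B\pi)\ne0$, we have $k\ge n$. The universal cover has dimension $n$, so $k=n$ and $X$ is a point. Thus $(M,d_g)$ is isometric to a closed flat manifold. The isometry is smooth off $S$ by the Myers–Steenrod theorem. ∎

*Proof of Theorem A.* Suppose that $M$ has no smooth psc metric. By the Stolz–Jung theorem, $c_*[M]\neq0$ in $H_n(B\pi;\mathbb Z)$. Theorem D then shows that the universal cover of $M$ is contractible, and hence spin. This is a contradiction. ∎
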